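\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A wall-crossing formula for multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every lattice in $\C$, we prove that an ordered product of rescaled and explicitly twisted single-valued associators, one for each primitive vector, is the identity. Conversely, this formula determines the single-valued associator, and hence the complexified motivic Lie algebra, from its terms of weight at most $11$. The formula involves all depths at once. Its quadratic part gives the even and the odd period polynomials.
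\end{abstract}
\maketitle

\section{Introduction}

For positive integers $k_1,\dots,k_r$ with $k_r\geq 2$, the number
\[
\zeta(k_1,\dots,k_r)=\sum_{0<n_1<\cdots<n_r}n_1^{-k_1}\cdots n_r^{-k_r}
\]
is a multiple zeta value of weight $k_1+\cdots+k_r$ and depth $r$. The motivic relations among these numbers are governed by a free Lie algebra $\g$ with generators $\sigma_3,\sigma_5,\dots$ (see \cite{DG,Br12}).

Cusp forms appear when one works modulo terms of other depths. Even period polynomials give the relations among the brackets $[\sigma_a,\sigma_b]$ in depth two \cite{Ih,Go}, and among double zeta values of even weight \cite{GKZ}. In odd weight Zagier \cite{Za} found relations coming from both even and odd period polynomials, and Li and Liu \cite{LL} proved that his list is complete. We give here one identity, valid in all weights and depths, which ties $\g$ to lattices and so to modular forms.

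Denote by $Y=\C\langle\langle y_2,y_3,\dots\rangle\rangle$ the algebra of noncommutative power series, where $y_k$ has weight $k$, and put $\partial=\ad y_2$. The Lie algebra $\g$ acts faithfully on $Y$ by derivations. Deligne's associator, which is the generating series of the single-valued multiple zeta values \cite{Br14}, acts by an automorphism $w$. The homogeneous components of $\log w$ freely generate $\g\otimes\C$. These facts are explained in Section \ref{galois}.

Let $T$ be a continuous automorphism of $Y$ such that $T-\mathrm{id}$ raises the weight by at least $3$. For $\lambda\in\C^\times$, define $T_\lambda$ by multiplying the component of $T$ which raises the weight by $n$ by $\lambda^{-n}$. For a lattice $\Lambda\subset\C$ of covolume $A$, put
\[
c_\lambda=\frac{\pi}{2A}\,\frac{\overline{\lambda}}{\lambda},\qquad
\Pi^{\pm}_\Lambda(T)=\prod_{\lambda\in\Lambda\ \mathrm{primitive}} e^{\pm c_\lambda\partial}\,T_\lambda\, e^{\mp c_\lambda\partial}.
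\]
The factors are written from left to right by increasing $\arg\lambda\in[0,2\pi)$. In bounded weight each factor is $\mathrm{id}+O(|\lambda|^{-3})$, so the product converges absolutely.

\begin{Thm}\label{wall}
For every lattice $\Lambda\subset\C$ we have
\[
\Pi^{+}_\Lambda(w)=\Pi^{-}_\Lambda(w)=\mathrm{id}.
\]
\end{Thm}

The proof has three steps.\\
Step $1$: We multiply the series $1+\sum_k y_k(z+\nu)^{-k}$ over $\nu\in\Lambda$, in the order defined by a half-plane, and renormalize the product.\\
Step $2$: We rotate the half-plane. When its boundary crosses a primitive vector $\lambda$, the product jumps by a twist of $w_\lambda$.\\
Step $3$: We show that the product varies only by these jumps. A full turn restores the original order, so the jumps compose to the identity.

Apart from finitely many initial terms, the formula characterizes $w$.

\begin{Thm}\label{unique}
Let $T$ be a continuous automorphism of $Y$ which induces the identity on the abelianization of $Y$. Suppose that $T-w$ raises the weight by at least $12$, and that $\Pi^{+}_\Lambda(T)=\Pi^{-}_\Lambda(T)=\mathrm{id}$ for every lattice $\Lambda$. Then $T=w$.
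\end{Thm}

The Lie algebra $\g$ is now known to be cut out by the associator equations \cite{OAI,Wi,Hi}. Theorem \ref{unique} describes $\g\otimes\C$ in a different way. The automorphism $T$ is not assumed to satisfy any associator or double shuffle equation, nor even to come from the fundamental group of $\mathbb{P}^1-\{0,1,\infty\}$.

To see the period polynomials, we look at the quadratic part of the formula. As in \cite{LL}, denote by $W_k^+$ the space of odd rational period polynomials of weight $k$, and by $W_k^-$ the space of even ones without constant term. Let $\mathfrak{f}$ be the free Lie algebra over $\Q$ on $\partial,\sigma_3,\sigma_5,\dots$, where $\partial$ has weight $2$. It acts on $Y$.

\begin{cor}\label{period}
Write $p=\sum p_mX^m$, and let $a,b$ run over odd integers $\geq3$.\\
$(1)$ If $p\in W_k^-$, then some element of $\g$ of the form
\[
\sum_{a+b=k}p_{a-1}[\sigma_a,\sigma_b]+(\text{brackets of length}\geq4)
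\]
acts on $Y$ by an inner derivation.\\
$(2)$ If $p\in W_k^+$, then some element of $\mathfrak{f}$ of the form
\[
\sum_{a+b=k-2}b\,p_{a}[[\partial,\sigma_a],\sigma_b]+(\text{brackets of length}\geq5)
\]
acts on $Y$ by zero.
\end{cor}

Two relations for each cusp form are also expected in the Lie algebras attached to $q$-analogues of multiple zeta values \cite{BK,BKS}.

Several ingredients are known. Ordered lattice sums for a fixed rational direction are the multiple Eisenstein series of \cite{GKZ,BT} and the multiple $\wp$-functions of \cite{KK}; for their modular transformation law see Kina \cite{Ki}. Proposition \ref{row} is Bouillot's reduction of multitangent functions \cite{Bo}, and its link with the motivic coaction is due to Bachmann and Tasaka \cite{BT}. Lemma \ref{pairing} is a variant of computations in \cite{KZ,DO}. The shape of Theorem \ref{wall}, and its name, follow Kontsevich and Soibelman \cite{KS}. The contribution of this paper is Theorems \ref{wall} and \ref{unique}.

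These results fall short of the main open problem about the depth, the Broadhurst--Kreimer conjecture \cite{BrK,Br21}. We do not prove it, and we do not show that the elements in Corollary \ref{period} generate all relations.

\section{Motivic Galois action}\label{galois}

We recall what we need from \cite{DG,Br12,Br14}. The group-like series in two noncommuting letters $e_0,e_1$ form a group under the Ihara product
\[
g\circ h=g\,\beta_g(h),
\]
where $\beta_g$ is the automorphism with $\beta_g(e_0)=g^{-1}e_0g$ and $\beta_g(e_1)=e_1$. One has $\beta_{g\circ h}=\beta_g\beta_h$. The unipotent radical $U$ of the motivic Galois group of mixed Tate motives over $\Z$ embeds in this group. Its graded Lie algebra is $\g$, and we choose generators
\[
\sigma_n=(\ad e_0)^{n-1}e_1+(\text{terms of degree}\geq2\text{ in }e_1),\qquad n\geq3\text{ odd}.
\]

For a word $u$, let $\zeta(u)$ be its regularized iterated integral from $0$ to $1$. Here $e_0$ stands for $dt/t$, $e_1$ stands for $dt/(1-t)$, and the leftmost letter is nearest to $0$. Put
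\[
\Phi=\sum_u\zeta(u)\,u,\qquad \Phi^-(e_0,e_1)=\Phi(-e_0,-e_1).
\]
Deligne's associator $W$ is defined by $W\circ\Phi^-=\Phi$. It belongs to $U(\R)$ by \cite[Section 5]{Br14}.

Changing the signs of $e_0$ and $e_1$ sends $W$ to its inverse in $U$. Hence its logarithm in $U$ has components of odd weight only. The coefficient of $e_1e_0^{n-1}$ is additive for the Ihara product of these series, so the component of odd weight $n$ is
\begin{equation}\label{logW}
2\zeta(n)\sigma_n+(\text{brackets of length}\geq3).
\end{equation}
In particular these components freely generate $\g\otimes\C$.

Put $y_k=e_1e_0^{k-1}$. The automorphism $\beta_g$ preserves the subalgebra
\[
\C\oplus e_1\C\langle\langle e_0,e_1\rangle\rangle=\C\langle\langle y_1,y_2,\dots\rangle\rangle
\]
and fixes $y_1$. It therefore acts on the quotient by the closed ideal generated by $y_1$, which is $Y$. Denote by $\varphi$ and $w$ the automorphisms of $Y$ induced by $\Phi$ and $W$. If $\rho_\lambda(y_k)=\lambda^{-k}y_k$, then the rescaling of the introduction is $T_\lambda=\rho_\lambda T\rho_\lambda^{-1}$. We use this notation for $\varphi$ too. Then
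\begin{equation}\label{wphi}
w_\lambda=\varphi_\lambda\,\varphi_{-\lambda}^{-1}.
\end{equation}

\begin{prop}\label{faithful}
The action of $\g$ on $Y$ is faithful.
\end{prop}
\begin{proof}
An element $\psi\in\g$ of weight $n$ sends $y_k$ to $e_1e_0^{k-1}\psi-e_1\psi e_0^{k-1}$. Let $u$ be a word of weight $n$ in $y_2,y_3$, and take $k>n+1$. The coefficient of $y_ku$ in the image of $y_k$ is then the coefficient of $u$ in $\psi$. By Brown's theorem \cite{Br12}, the motivic multiple zeta values with entries $2$ and $3$ span all motivic multiple zeta values. So these coefficients determine $\psi$.
\end{proof}

For a totally ordered family of elements $u_i$ with $\sum\|u_i\|<\infty$, we write
\[
\prod_i(1+u_i)=\sum_{r\geq0}\ \sum_{i_1<\cdots<i_r}u_{i_1}\cdots u_{i_r}.
\]
This is the limit of the finite subproducts. All norms and limits are taken modulo the words of weight greater than an arbitrary fixed bound. Define
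\[
S(z)=1+\sum_{k\geq2}y_kz^{-k},\qquad
R_\lambda(z)=1+\sum_{k\geq2}y_k\sum_{n\in\Z}(z+n\lambda)^{-k}.
\]
Notice that $R_{-\lambda}=R_\lambda$.

\begin{prop}\label{row}
For $\lambda\in\C^\times$ and $z\notin\Z\lambda$, we have
\[
\prod_{n\in\Z}S(z+n\lambda)=\varphi_\lambda\bigl(R_\lambda(z)\bigr).
\]
\end{prop}
\begin{proof}
After applying $\rho_\lambda$, it suffices to treat $\lambda=1$. Write the left side as $P^-(z)S(z)P^+(z)$, where $P^-$ and $P^+$ are the products over $n<0$ and $n>0$.

The coefficient of a nonempty word in this product is meromorphic and $1$-periodic. It has poles only in $\Z$, and it tends to $0$ as $\im z\to\pm\infty$. It is therefore a linear combination of $1$, $\pi\cot\pi z$ and the series $\sum_n(z+n)^{-k}$ with $k\geq2$. The two limits show that the first two functions do not occur. So it remains to prove that
\begin{equation}\label{polar}
\varphi(y_k)=\text{the coefficient of }z^{-k}\text{ in }P^-(z)S(z)P^+(z)\qquad(k\geq2).
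\end{equation}

The regularized integral of $e_0^s$ from $0$ to $t$ is $(\log t)^s/s!$. Integrating term by term, we get for small $z$ and $k_i\geq 2$
\[
\sum_{s\geq0}\zeta(e_0^s\,y_{k_1}\cdots y_{k_r})z^s=\sum_{0<n_1<\cdots<n_r}\prod_i(z+n_i)^{-k_i}.
\]
This is the coefficient of $y_{k_1}\cdots y_{k_r}$ in $P^+(z)$. The coefficient of a word in $\Phi^{-1}$ is that of the reversed word in $\Phi^-$. Hence the coefficient of $y_{k_1}\cdots y_{k_r}$ in $\varphi(y_k)=e_1\Phi^{-1}e_0^{k-1}\Phi$ is
\[
\sum_{j=1}^r\ \sum_{s+s'=k_j-k}(-1)^{s+k_1+\cdots+k_{j-1}}\,
\zeta(e_0^s\,y_{k_{j-1}}\cdots y_{k_1})\,\zeta(e_0^{s'}y_{k_{j+1}}\cdots y_{k_r}).
\]
The sign and the first zeta value form the coefficient of $z^sy_{k_1}\cdots y_{k_{j-1}}$ in $P^-(z)$. The second zeta value is the coefficient of $z^{s'}y_{k_{j+1}}\cdots y_{k_r}$ in $P^+(z)$. This proves \eqref{polar}.
\end{proof}

\begin{prop}\label{three}
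The automorphism $w$ induces the identity on the abelianization of $Y$. The component of weight $3$ of $\log w$ is $2\zeta(3)D$, where
\[
D(y_k)=[y_k,y_3]+2[y_2,y_{k+1}].
\]
\end{prop}
\begin{proof}
In the abelianization, the products in Proposition \ref{row} for $\lambda=1$ and $\lambda=-1$ coincide. So $\varphi_1$ and $\varphi_{-1}$ agree there. The second assertion follows from \eqref{wphi}, \eqref{polar} and
\[
P^{\pm}(z)=1+y_2\bigl(\zeta(2)\mp2\zeta(3)z+\cdots\bigr)+y_3\bigl(\pm\zeta(3)+\cdots\bigr)+\cdots.\qedhere
\]
\end{proof}

\section{Crossing the walls}

Throughout this section $\Lambda$ is fixed, and $\lambda$ denotes a primitive vector of $\Lambda$. Put $\theta_\lambda=\arg\lambda\in[0,2\pi)$. We work modulo the words of weight greater than a fixed integer $M$, so that $Y$ is finite dimensional.

Let $\J$ be the space of functions on $[0,2\pi]$ of the form
\[
F(\theta)=a+\sum_{\theta_\lambda\geq\theta}a_\lambda,\qquad \|F\|=|a|+\sum_\lambda|a_\lambda|<\infty.
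\]
The product of the indicator functions of two intervals $[0,\theta_\lambda]$ is again such a function. Hence $\J$ is a Banach algebra. The value $F(\theta)$ and the right limit $F(\theta+)$ are continuous algebra homomorphisms $\J\to\C$. Since $a_\lambda=F(\theta_\lambda)-F(\theta_\lambda+)$, an element of $\J$ without jumps is constant.

The main point is the following.

\begin{prop}\label{key}
For every $z\notin\Lambda$ there is an invertible $X_z\in\J\otimes Y$ with these properties.\\
$(1)$ $X_z(0)=X_z(2\pi)$.\\
$(2)$ For every $\lambda$ there is an element $E_{\lambda,z}\in Y$ such that
\begin{align*}
X_z(\theta_\lambda)&=e^{-c_\lambda y_2}\,\varphi_{\lambda}(E_{\lambda,z})\,e^{-c_\lambda y_2},\\
X_z(\theta_\lambda+)&=e^{-c_\lambda y_2}\,\varphi_{-\lambda}(E_{\lambda,z})\,e^{-c_\lambda y_2}.
\end{align*}
$(3)$ Modulo words of length $\geq2$ we have $X_z\equiv1+\sum_{k}y_k\wp_k(z)$, where $\wp_k$ is an elliptic function with a pole of order $k$ at $0$.
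\end{prop}

We begin with the construction. For $\kappa\in\Lambda-\{0\}$, let $\chi_\kappa(\theta)$ be $1$ if $\arg\kappa\in[\theta,\theta+\pi)$ modulo $2\pi$, and $0$ otherwise. Put $\chi_0=0$. Then $\chi_\kappa\in\J$, $\|\chi_\kappa\|\leq3$ and $\chi_\kappa(0)=\chi_\kappa(2\pi)$. Each $\theta$ defines a total order on $\Lambda$, in which $\nu\prec\nu'$ means $\chi_{\nu'-\nu}(\theta)=1$. The right limits define total orders in the same way.

Given $\lambda$, choose $\mu$ with $\Lambda=\Z\lambda+\Z\mu$ and $\im(\mu/\lambda)>0$. We call the sets $m\mu+\Z\lambda$ rows. Both at $\theta_\lambda$ and at $\theta_\lambda+$, the rows are ordered by increasing $m$. Each row is ordered in the direction $\lambda$ at $\theta_\lambda$, and in the direction $-\lambda$ at $\theta_\lambda+$.

Write $\sum^{\lambda}$ for a sum taken first along each row and then over the rows. The transformation law of the Eisenstein series of weight two says that
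\begin{equation}\label{G2}
\sideset{}{^\lambda}\sum_{\kappa\neq0}\kappa^{-2}=G+2c_\lambda,
\end{equation}
where $G$ depends only on $\Lambda$. Let $\wp$ be the Weierstrass function. Put $\wp_2=\wp+G$, and $\wp_k(z)=\sum_{\nu\in\Lambda}(z+\nu)^{-k}$ for $k\geq3$. For $\nu\in\Lambda$, define
\begin{align*}
h_\nu&=\frac{G}{2}+\sum_{\kappa\neq0}\chi_{-\kappa}\bigl((z+\nu+\kappa)^{-2}-\kappa^{-2}\bigr),\\
B_\nu&=e^{h_\nu y_2}\,S(z+\nu)\,e^{-(h_\nu+(z+\nu)^{-2})y_2},
\end{align*}
and put
\begin{equation}\label{X}
X_z=\Bigl(\sum_{r\geq0}\ \sum_{\nu_1,\dots,\nu_r\in\Lambda}\ \prod_{i=1}^{r-1}\chi_{\nu_{i+1}-\nu_i}\cdot(B_{\nu_1}-1)\cdots(B_{\nu_r}-1)\Bigr)e^{\wp_2(z)y_2}.
\end{equation}
At any $\theta$ or $\theta+$, the sum in parentheses is the product of the $B_\nu$ in the corresponding order.

\begin{lem}\label{conv}
The series defining $h_\nu$ and $X_z$ converge absolutely in $\J$ and in $\J\otimes Y$.
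\end{lem}
\begin{proof}
In $h_\nu$, the terms with $|\kappa|\leq2|z+\nu|$ contribute $O(\log(2+|\nu|))$ to the norm. Each remaining term is $O(|z+\nu||\kappa|^{-3})$, and together they contribute $O(1)$.

The element $S(u)e^{-u^{-2}y_2}-1$ begins in weight $3$ and is $O(|u|^{-3})$ for large $u$. After conjugating by $e^{h_\nu y_2}$, we get
\[
\|B_\nu-1\|=O\bigl((1+|\nu|)^{-3}\log^M(2+|\nu|)\bigr).
\]
This is summable over $\Lambda$. Only the terms with $r\leq M/3$ contribute to \eqref{X}, so the lemma follows.
\end{proof}

\begin{lem}\label{atwall}
Property $(2)$ of Proposition \ref{key} holds with
\[
E_{\lambda,z}=\prod_{m\in\Z}R_\lambda(z+m\mu).
\]
\end{lem}
\begin{proof}
The product converges, because $R_\lambda(z+m\mu)-1$ decays exponentially in $|m|$. We evaluate at $\theta_\lambda$ or at $\theta_\lambda+$, and take the upper or lower sign accordingly.

By symmetry, the part $\kappa\prec0$ of the sum \eqref{G2} equals $G/2+c_\lambda$. Hence
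\[
h_\nu=-c_\lambda+\sideset{}{^\lambda}\sum_{\kappa\prec\nu}(z+\kappa)^{-2}.
\]
If $\nu'$ follows $\nu$ in its row, then $h_{\nu'}=h_\nu+(z+\nu)^{-2}$. So the exponentials telescope along each row. Put
\[
H_m=-c_\lambda+\sum_{m'<m}\ \sum_{n\in\Z}(z+m'\mu+n\lambda)^{-2}.
\]
By Proposition \ref{row}, the product of the $B_\nu$ over the $m$-th row is
\[
e^{H_my_2}\,\varphi_{\pm\lambda}\bigl(R_\lambda(z+m\mu)\bigr)\,e^{-H_{m+1}y_2}.
\]
The product over $m$ telescopes again. We have $H_m\to-c_\lambda$ as $m\to-\infty$. By \eqref{G2}, $H_m\to\wp_2(z)+c_\lambda$ as $m\to+\infty$. Multiplying on the right by $e^{\wp_2(z)y_2}$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{conv}, $X_z$ lies in $\J\otimes Y$. It is invertible since $X_z-1$ is nilpotent. Property $(1)$ holds because it holds for every $\chi_\kappa$. Property $(2)$ is Lemma \ref{atwall}. Finally $B_\nu\equiv1+\sum_{k\geq3}y_k(z+\nu)^{-k}$ modulo words of length $\geq2$, which gives $(3)$.
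\end{proof}

\begin{proof}[Proof of Theorem \ref{wall}]
For $z,z'\notin\Lambda$, put $F=X_{z'}^{-1}X_z\in\J\otimes Y$. By Proposition \ref{key}$(2)$, the values of $F$ at $\theta_\lambda$ and $\theta_\lambda+$ are
\[
e^{c_\lambda\partial}\varphi_{\pm\lambda}\bigl(E_{\lambda,z'}^{-1}E_{\lambda,z}\bigr).
\]
So \eqref{wphi} gives
\[
F(\theta_\lambda)=v_\lambda\bigl(F(\theta_\lambda+)\bigr),\qquad v_\lambda=e^{c_\lambda\partial}w_\lambda e^{-c_\lambda\partial}.
\]
Define
\[
V(\theta)=\prod_{\theta_\lambda<\theta}v_\lambda=\mathrm{id}+\sum_{\theta_\lambda<\theta}V(\theta_\lambda)(v_\lambda-\mathrm{id}).
\]
Then $V\in\J\otimes\mathrm{End}(Y)$ and $V(\theta_\lambda+)=V(\theta_\lambda)v_\lambda$. The function $V(\theta)F(\theta)$ lies in $\J\otimes Y$ and has no jumps, so it is constant. Comparing $\theta=0$ with $\theta=2\pi$, we find that the algebra automorphism $V(2\pi)=\Pi^+_\Lambda(w)$ fixes $F(0)$.

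By Proposition \ref{key}$(3)$,
\[
F(0)-1\equiv\sum_{k=2}^My_k\bigl(\wp_k(z)-\wp_k(z')\bigr)
\]
modulo words of length $\geq2$. The functions $1,\wp_2,\dots,\wp_M$ are linearly independent, so these linear terms span $\C y_2+\cdots+\C y_M$ as $z,z'$ vary. Hence the elements $F(0)$ generate $Y$, and $\Pi^+_\Lambda(w)=\mathrm{id}$.

For $F=X_zX_{z'}^{-1}$ the same argument applies with $-c_\lambda$ in place of $c_\lambda$, and gives $\Pi^-_\Lambda(w)=\mathrm{id}$. Since $M$ was arbitrary, the theorem is proved.
\end{proof}

\section{Period polynomials and uniqueness}

For odd $a,b\geq3$ and $j\in\{0,1\}$, define
\[
C^j_{a,b}(\Lambda)=\sum_{\lambda,\mu\in\Lambda-\{0\}}\sgn\bigl(\im(\mu/\lambda)\bigr)\,c_\lambda^{\,j}\,\lambda^{-a}\mu^{-b}.
\]
Here $\lambda$ and $\mu$ need not be primitive. As a function of $\tau$, with $\Lambda=\Z\tau+\Z$, this sum is modular of weight $k=a+b+2j$. For a cusp form $f$ of weight $k$ and $0\leq m\leq k-2$, put
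\[
r_m(f)=\int_0^{i\infty}f(\tau)\tau^m\,d\tau=\frac{m!\,L(f,m+1)}{(-2\pi i)^{m+1}}.
\]
Then $r_{k-2-m}(f)=(-1)^{m+1}r_m(f)$. If $f$ is a Hecke eigenform, the Euler product shows that $L(f,s)\neq0$ for $s>k/2+1$. We write $\langle\ ,\ \rangle$ for the Petersson product.

\begin{lem}\label{pairing}
Let $f$ be a normalized cuspidal eigenform of weight $k$. There are constants $\gamma_j(f)\neq0$ such that, whenever $a+b+2j=k$,
\[
\langle C^j_{a,b},f\rangle=\gamma_j(f)\,\frac{r_{a+j-1}(f)}{(a+j-1)!\,(b-1)!}.
\]
\end{lem}
\begin{proof}
Write $f=\sum a_nq^n$ and $\tau=x+iy$. Put $g(\tau)=\tau^{-b}(\pi/2y)^j$ and $P=\sum_{\gamma\in SL_2(\Z)}g|_k\gamma$.

The pairs $(\lambda,\mu)$ with $\im(\mu/\lambda)>0$ give half of $C^j_{a,b}$. They correspond to the integer matrices of determinant $n>0$. Since $\im(\mu/\lambda)=ny/|\lambda|^2$, the term of such a pair is $n^j\lambda^{-k}g(\mu/\lambda)$. In terms of the Hecke operators $\mathsf{T}(n)$, this means
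\[
C^j_{a,b}=2\sum_{n\geq1}n^{j+1-k}\,\mathsf{T}(n)P.
\]
The sum of the absolute values of all terms is bounded on the standard fundamental domain. We may therefore integrate termwise and unfold. As the $\mathsf{T}(n)$ are self-adjoint,
\[
\langle C^j_{a,b},f\rangle=4L(f,k-1-j)\int_0^\infty\!\!\int_{\R}g(\tau)\overline{f(\tau)}\,y^{k-2}\,dx\,dy.
\]
By the residue theorem,
\[
\int_\R\tau^{-b}\overline{f(\tau)}\,dx=\frac{(-2\pi i)^b}{(b-1)!}\sum_{n\geq1}a_nn^{b-1}e^{-4\pi ny}.
\]
The last sum is a multiple of $f^{(b-1)}(2iy)$, so it decays rapidly at $0$ and at $\infty$. Its Mellin transform is $\Gamma(s)(4\pi)^{-s}L(f,s-b+1)$. At $s=k-1-j$ this involves $L(f,a+j)$, and we obtain the lemma with
\[
\gamma_j(f)=4\Bigl(\frac{\pi}{2}\Bigr)^j\frac{(k-2-j)!\,(-2\pi i)^{k-j}}{(4\pi)^{k-1-j}}\,L(f,k-1-j).
\]
This is nonzero because $k\geq12$.
\end{proof}

\begin{lem}\label{log}
Write $\log T=\sum_{n\geq3}t_n$, where the derivation $t_n$ raises the weight by $n$. The part of $\log\Pi^\pm_\Lambda(T)$ which is linear in the $t_n$ is
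\[
\sum_{n}\ \sum_{\lambda\ \mathrm{primitive}}\lambda^{-n}e^{\pm c_\lambda\ad\partial}(t_n).
\]
The part which is quadratic in the $t_n$ with $n$ odd, and has degree at most one in $\partial$, is
\[
\sum_{a,b\ \mathrm{odd}}\frac{1}{8\zeta(a)\zeta(b)}\Bigl(C^0_{a,b}(\Lambda)\,[t_a,t_b]\pm2\,C^1_{a,b}(\Lambda)\,[[\partial,t_a],t_b]\Bigr).
\]
\end{lem}
\begin{proof}
The factor belonging to $\lambda$ is $\exp\xi_\lambda$, where $\xi_\lambda=\sum_n\lambda^{-n}e^{\pm c_\lambda\ad\partial}(t_n)$. By the Baker--Campbell--Hausdorff formula,
\[
\log\Pi^\pm_\Lambda(T)=\sum_\lambda\xi_\lambda+\frac14\sum_{\lambda,\mu}\sgn(\theta_\mu-\theta_\lambda)[\xi_\lambda,\xi_\mu]+\cdots,
\]
with sums over primitive vectors. The terms with odd $n$ in $\xi_\lambda$ are odd functions of $\lambda$. For these terms we may replace $\sgn(\theta_\mu-\theta_\lambda)$ by its part which is odd in both $\lambda$ and $\mu$. That part is $\frac12\sgn\im(\mu/\lambda)$.

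Since $c_\lambda$ depends only on the line through $\lambda$, passing from primitive to all nonzero vectors multiplies the sum by $\zeta(a)\zeta(b)$. The two terms linear in $\partial$ agree after exchanging $(\lambda,a)$ and $(\mu,b)$.
\end{proof}

\begin{lem}\label{central}
Let $\delta$ be a homogeneous derivation of $Y$ with values in the commutator ideal. If $[D,\delta]=0$ and $\delta(Dy_2)=0$, then $\delta=0$.
\end{lem}
\begin{proof}
Put $u=\delta(y_2)$ and $v=\delta(y_3)$. Since $Dy_2=3[y_2,y_3]$, we have
\[
y_2v-y_3u=vy_2-uy_3.
\]
So the left side is unchanged when the first letter of each word is moved to the end. None of its words begins with a letter $y_k$ with $k\geq4$, hence none contains such a letter. Thus $u\in\C\langle y_2,y_3\rangle$.

Next, $Du=\delta(Dy_2)=0$. The terms containing $y_4$ show that $u$ is killed by the derivation $y_2\mapsto0$, $y_3\mapsto[y_2,y_4]$. The elements $y_2,y_3,[y_2,y_4]$ freely generate a subalgebra, so we may substitute $y_3$ for $[y_2,y_4]$. The resulting derivation counts the letters $y_3$, and therefore $u\in\C[y_2]$. But $\C[y_2]$ meets the commutator ideal in $0$, so $u=0$.

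Now $[y_2,v]=0$. The centralizer of $y_2$ among polynomials is $\C[y_2]$, so $v=0$. Finally, suppose that $\delta(y_k)=0$. Applying $\delta$ to the formula for $D(y_k)$ gives $[y_2,\delta(y_{k+1})]=0$, and as before $\delta(y_{k+1})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Write $\log w=\sum t_n$ and $\log T=\sum(t_n+\delta_n)$. Recall that $t_n=0$ for even $n$ and that $t_3=2\zeta(3)D$. By the hypothesis and Proposition \ref{three}, each $\delta_n$ has values in the commutator ideal.

Suppose that $T\neq w$, and let $N\geq12$ be the least index with $\delta_N\neq0$. By Theorem \ref{wall},
\begin{equation}\label{diff}
\log\Pi^\pm_\Lambda(T)-\log\Pi^\pm_\Lambda(w)=0.
\end{equation}
Terms of degree $\geq3$ in the $t_n$ and $\delta_n$ first contribute to this difference in weight $N+6$. So Lemma \ref{log} suffices for the weights used below. Put $\mathcal{E}_n=\sum_{\lambda\ \mathrm{primitive}}\lambda^{-n}$. For even $n$ this is a nonzero Eisenstein series.

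In weight $N$, \eqref{diff} reads $\mathcal{E}_N\delta_N=0$. Hence $N$ is odd and $N\geq13$. In weight $N+1$ it gives $\delta_{N+1}=0$. In weight $N+3$ it then reads
\[
\mathcal{E}_{N+3}\,\delta_{N+3}+\frac{1}{2\zeta(N)}\,C^0_{N,3}\,[\delta_N,D]=0.
\]
As $N+3\geq16$, there is a cuspidal eigenform $f$ of this weight. It is orthogonal to $\mathcal{E}_{N+3}$. By Lemma \ref{pairing} it is not orthogonal to $C^0_{N,3}$, because $L(f,N)\neq0$. Therefore
\[
[D,\delta_N]=0,\qquad\delta_{N+3}=0.
\]

In weight $N+5$ we subtract the two equations \eqref{diff}. Only the terms of odd degree in $\partial$ remain, and we get
\[
C^1_{3,N}\,[[\partial,D],\delta_N]+C^1_{N,3}\,[[\partial,\delta_N],D]=0.
\]
Since $D$ and $\delta_N$ commute, both brackets equal $\ad\bigl(\delta_N(Dy_2)\bigr)$. Let $f$ now be a normalized cuspidal eigenform of weight $N+5$. Then $r_3(f)=r_N(f)$, and this number is nonzero because $L(f,N+1)\neq0$. By Lemma \ref{pairing},
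\[
\langle C^1_{3,N}+C^1_{N,3},f\rangle=\gamma_1(f)\,\frac{(N+3)\,r_N(f)}{3!\,N!}\neq0.
\]
So $\delta_N(Dy_2)$ is central in $Y$. It has positive weight, hence it is zero. Lemma \ref{central} now gives $\delta_N=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{period}]
Form the product $\Pi^+_\Lambda$ in the completed enveloping algebra of $\mathfrak{f}\otimes\C$, using the elements \eqref{logW} as the $t_n$. Let $L_k(\Lambda)\in\mathfrak{f}\otimes\C$ be the component of weight $k$ of its logarithm. By Theorem \ref{wall}, it acts on $Y$ by zero, and so does its image under $\partial\mapsto-\partial$.

For $j\in\{0,1\}$, let $\mathfrak{r}_j\subset\mathfrak{f}$ be the space of elements of weight $k$ which act by zero and whose terms have degree $\equiv j\pmod 2$ in $\partial$. The action of $\mathfrak{f}$ is defined over $\Q$. Hence the even and odd parts of $L_k(\Lambda)$ lie in $\mathfrak{r}_0\otimes\C$ and $\mathfrak{r}_1\otimes\C$.

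Let $\pi_j$ be the projection to the part of degree $2$ in the $\sigma_n$ and degree $j$ in $\partial$. By Lemma \ref{log}, the space $\pi_j(\mathfrak{r}_j)\otimes\C$ contains
\[
\sum_{a+b+2j=k}C^j_{a,b}(\Lambda)\,[(\ad\partial)^j\sigma_a,\sigma_b]
\]
for every $\Lambda$. It also contains the Petersson product of this function with any cuspidal eigenform $f$. Put $p_m=\binom{k-2}{m}r_m(f)$. By Lemma \ref{pairing}, this product is a nonzero multiple of the sum displayed in $(1)$ if $j=0$, and of the sum displayed in $(2)$ if $j=1$.

By the Eichler--Shimura theorem \cite{KZ}, as $f$ varies the polynomials
\[
\sum_{\substack{0<m<k-2\\ m\ \mathrm{even}}}p_mX^m\qquad\text{and}\qquad\sum_{m\ \mathrm{odd}}p_mX^m
\]
span $W_k^-\otimes\C$ and $W_k^+\otimes\C$. So for every rational $p$ the displayed sum lies in $\pi_j(\mathfrak{r}_j)$.

In even weight every bracket contains an even number of the $\sigma_n$. This gives the asserted lengths of the remaining terms, and $(2)$ follows. For $(1)$, take the part without $\partial$ of the element of $\mathfrak{r}_0$, and note that the ideal generated by $\partial$ acts by inner derivations.
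\end{proof}

\begin{rem}
In weight $12$, Corollary \ref{period} says that $[\sigma_3,\sigma_9]-3[\sigma_5,\sigma_7]$ acts on $Y$ by an inner derivation, which is nonzero by Proposition \ref{faithful}. The odd period polynomial $4X^9-25X^7+42X^5-25X^3+4X$ gives a relation which begins with
\[
35[[\partial,\sigma_3],\sigma_7]-42[[\partial,\sigma_5],\sigma_5]+15[[\partial,\sigma_7],\sigma_3].
\]
Each of its other terms contains $\partial$ three times and $\sigma_3$ twice.
\end{rem}

\end{document}
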